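\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Rp}{\mathbb{R}^2_+}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Lt}{\mathcal{L}_{\rm top}}
\newcommand{\Lb}{\mathcal{L}_{\rm bot}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Growth of every norm of positive order]{Nearly exponential growth of every norm of positive order for the Euler equation on the whole plane}
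\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q31, 76B03, 76B47}
\keywords{Euler equation, small scale creation, fractional Sobolev norms, Lamb dipole, separatrix map, chaotic advection}

\begin{abstract}
Chen and Zhang constructed smooth finite energy solutions of the Euler equation on $\R^2$ for which the Lipschitz norm of the vorticity exceeds any prescribed rate $\exp(o(t))$ along a sequence of times, and exceeds $\exp(t/\log_*t)$ at all large times. We obtain these rates, in the same class of data, simultaneously for all the norms $W^{s,p}$ with $s>0$ and $1\le p\le\infty$, and for the length of the level sets of the vorticity. Along the sequence of times, the gradient is large on sets of almost polynomial measure, and for such sets our exponent is optimal up to an almost logarithmic factor. We also construct a smooth finite energy solution whose vorticity gradient grows like a stretched exponential on sets whose area tends to infinity. The mechanism is repeated folding: a chain of very weak vortices, placed in front of a traveling dipole, makes the particle motion chaotic in a layer along its separatrix.
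\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Euler equation and norms of low order}

The vorticity $\omega$ of an ideal incompressible fluid filling the plane obeys
\be
\label{euler}
\pa_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega,\qquad K(x)=\frac{1}{2\pi}\frac{x^\perp}{|x|^2},\qquad\omega_{|t=0}=\omega_0,
\ee
with $x^\perp=(-x_2,x_1)$. We take the data in the space of smooth integrable vorticities with finite energy,
$$\cX=\Big\{\omega_0\in L^1(\R^2)\cap\bigcap_{m\ge0}H^m(\R^2)\ :\ K*\omega_0\in L^2(\R^2)\Big\}.$$
The solution is then global and smooth, and $\|\nabla\omega(t)\|_{L^\infty}$ grows at most double exponentially \cite{MB}.

A large Lipschitz norm says little about the complexity of a flow. One layer of unit length and thickness $h$, across which $\omega$ changes by one, has a gradient of size $1/h$. Yet its norms in $W^{1,1}$, and in $W^{s,p}$ for $sp<1$, stay bounded as $h\to0$. In a bounded region, these norms become large only when there are many layers. To treat all such norms together, we set for $0<s\le1$
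\be
\label{seminorm}
[f]_s=\sup_{x_0\in\R^2}\ \sup_{0<|z|\le1}\ \frac1{|z|^s}\int_{B_3(x_0)}|f(x+z)-f(x)|\,dx.
\ee
This quantity is nondecreasing in $s$, and H\"older's inequality gives
\be
\label{dominated}
[f]_s\le C_{s,p}\|f\|_{W^{s,p}(\R^2)},\qquad1\le p\le\infty.
\ee
Moreover, by the coarea formula,
\be
\label{coarea}
[f]_1\le\sup_{x_0}\int_\R{\rm length}\big(\{f=c\}\cap B_4(x_0)\big)\,dc.
\ee
We ask how fast $[\omega(t)]_s$ can grow when $s$ is arbitrarily small.

\subsection{Earlier work on small scale creation}

\noindent{\it The Lipschitz norm}. Kiselev and \v Sver\'ak \cite{KS} showed that the double exponential bound is attained in a disk, and asked about domains without boundary. For the torus, see Denisov \cite{Den} and Zlato\v s \cite{Zla}. In the plane, linear and superlinear growth for compactly supported data were obtained in \cite{CJ} and \cite{JYZ}, and generic unboundedness in \cite{AS}.

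\medskip

\noindent{\it Infinitely many dipoles}. Chen and Zhang \cite[Theorem 1.1]{CZ} found data in $\cX$ for which $\log\|\nabla\omega(t)\|_{L^\infty}$ beats any given sublinear function along a sequence of times, and beats $t/\log_*t$ at all large times. Del Pino, Musso and Wei \cite[Theorem 1.2]{DMW} multiplied the second rate by $n^{1/\log\log n}$, where $n=2+\log_*t$. Both papers also contain much faster examples with infinite energy. In both, the gradient comes from one filament which is flattened at a hyperbolic point.

\medskip

\noindent{\it Weaker norms}. Drivas, Elgindi and Jeong \cite{DEJ} proved that level sets filament near stable steady states, and found a patch whose perimeter grows at least linearly. For a perturbed dipole, \cite[Theorem 1.3]{DMW} gives linear growth of $\|\nabla\omega\|_{L^1}$ and superlinear growth of $\|\nabla\omega\|_{L^p}$ for $p>1$. We know of no published lower bound close to exponential for $\|\nabla\omega\|_{L^1}$, or for $W^{s,p}$ with $sp<1$, for data in $\cX$.

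\medskip

\noindent{\it Chaotic advection}. The description of the motion near a perturbed separatrix as an alternation of kicks and twists is classical, see Chirikov \cite{Chi}. Rom-Kedar, Leonard and Wiggins \cite{RLW} studied the resulting chaos for a vortex pair in an oscillating external strain. For maps with large kicks, one obtains hyperbolicity by discarding the few orbits which visit thin critical strips, as in Blumenthal \cite{Blu}. We use these ideas, but here the kicks must be produced by the unforced fluid itself.

\subsection{Statement of the results}

As in \cite{CZ}, $\log_*t$ is the least number of successive logarithms which take $t$ to a value at most one.

\begin{theorem}[Growth of every norm of positive order]
\label{thmmain}
Let $\Gamma,\gamma:[1,\infty)\to[1,\infty)$ and $\Lambda:\N\to[1,\infty)$ satisfy, at infinity,
$$\frac{\Gamma(t)}t\to0,\qquad\gamma(t)\to+\infty,\qquad\frac{\log\Lambda(n)}{\log n}\to0.$$
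There is $\omega_0\in\cX$, odd in $x_2$ and nonnegative on $\{x_2>0\}$, whose solution has the following properties for every $s\in(0,1]$.
\begin{enumerate}
\item {\em Any sublinear exponent along a sequence}: for some times $t_n\to+\infty$, independent of $s$,
\be
\label{mainseq}
\lim_{n\to\infty}\frac{\log[\omega(t_n)]_s}{\Gamma(t_n)}=+\infty.
\ee
\item {\em Size of the set of large gradients}: at the same times,
\be
\label{mainset}
\Big|\Big\{x:\ |\nabla\omega(t_n,x)|\ge e^{n\Gamma(t_n)}\Big\}\Big|\ge t_n^{-\gamma(t_n)}.
\ee
\item {\em All large times}:
\be
\label{mainall}
\lim_{t\to\infty}\frac{\log_*t}{t\,\Lambda(\log_*t)}\,\log[\omega(t)]_s=+\infty.
\ee
\end{enumerate}
Consequently, \eqref{mainseq} and \eqref{mainall} hold with $[\omega]_s$ replaced by $\|\omega\|_{W^{s,p}}$, for all $s>0$ and $1\le p\le\infty$.
\end{theorem}

At a lower rate, the set of large gradients can be made as large as we wish.

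\begin{theorem}[Growth on sets of unbounded area]
\label{thmarea}
\leavevmode
\begin{enumerate}
\item {\em Lower bound}: there are $\gamma_0>0$ and $\omega_0\in\cX$, odd in $x_2$ and nonnegative on $\{x_2>0\}$, such that for all large $t$,
$$\big|\big\{x:\ |\nabla\omega(t,x)|\ge\exp(t^{\gamma_0})\big\}\big|\ge t^{\gamma_0}.$$
\item {\em Upper bound}: for every nonzero $\omega_0\in\cX$ there is $C$ such that, for all $t,\ell>0$ and $p\ge2$,
\be
\label{upper}
\big|\big\{x:\ |\nabla\omega(t,x)|\ge e^\ell\|\nabla\omega_0\|_{L^\infty}\big\}\big|\le\Big(\frac{Cpt}\ell\Big)^p.
\ee
\end{enumerate}
\end{theorem}

The estimate \eqref{upper} is a standard one, in the spirit of \cite{CDL}, and is included for comparison.

\subsection{Comments on the results}

\noindent1. {\it Relation to earlier theorems}. The case $W^{1,\infty}$ of Theorem \ref{thmmain} contains \cite[Theorem 1.1]{CZ} and the lower bound of \cite[Theorem 1.2]{DMW}. The main new cases are $W^{1,1}$ and $W^{s,p}$ with $sp\le1$, for instance $H^s$ with $s$ small. By \eqref{coarea}, the same rates hold for the supremum of the lengths of the level sets inside disks of radius $4$.

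\medskip

\noindent2. {\it Optimality on large sets}. Take $p=\gamma(t)\log t$ and $\ell=3Cpt$ in \eqref{upper}. On a set of measure $t^{-\gamma(t)}$, the logarithm of the gradient therefore cannot be everywhere larger than a constant times $\gamma(t)\,t\log t$. Since $\gamma$ may grow arbitrarily slowly, the exponent in \eqref{mainset} is optimal up to an almost logarithmic factor. The choice $p=2$ shows that $\exp(t^{\gamma_0})$ cannot be replaced by $e^{ct}$ in Theorem \ref{thmarea}.

\medskip

\noindent3. {\it What is not proved}. We do not reach $[\omega(t)]_s\ge e^{ct}$ for a single solution, our data are not compactly supported, and we have not optimized $\gamma_0$. The question of \cite{KS} for finite energy solutions is not settled here.

\subsection{Strategy of the proof}

The core of the paper is Proposition \ref{propmain}. It gives exponential growth of $[\omega]_{1/k}$ up to an arbitrary time $T$, from data which are bounded in $H^k$ uniformly in $T$.\\

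\noindent{\bf Step 1:} {\it A chain of weak vortices}. Let $\Psi$ be the stream function of the smooth dipole of \cite{CZ}, in its own frame. On an exterior streamline close to the separatrix we place tiny vortices of circulation $\mu$, which pass over the dipole at the rate of $N$ per unit time. Here $N$ is a large power of $T$, and $\mu$ is a much larger power of $1/T$. The stability of the dipole bounds its reaction by $T^C\mu N$, with $C$ absolute.\\

\noindent{\bf Step 2:} {\it Kicks and twists}. Consider the particles on the interior streamlines $\Psi\sim\alpha=T^{13}\mu N$. Their value of $\Psi$ hardly changes before time $T$. However, the change they receive while traveling beside the chain varies with their phase at a rate at least $\mu N^2$. The period of revolution varies with $\Psi$ at the rate $1/\alpha$. Each revolution thus stretches by about $\mu N^2/\alpha$, a power of $T$, and it takes a time of order $\log T$.\\

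\noindent{\bf Step 3:} {\it From stretching to oscillation}. For most particles, the stretching per revolution lies between $A/T$ and $T^6A$, where $A$ is as large a power of $T$ as we like. The upper bound tells us on which scale the lower bound can be integrated. The two are close enough to detect any positive order of regularity.\\

\noindent{\bf Step 4:} {\it Assembly}. Rescaled copies of these solutions are put far from each other, by the method of \cite{CZ}.\\

Section \ref{secprelim} states the results which we borrow. Section \ref{secdipole} studies the flow near the separatrix, Section \ref{secfinite} contains the construction on $[0,T]$, and Section \ref{secproofs} proves the theorems.

\medskip

\noindent{\bf Notations}. Odd means odd in $x_2$. An odd function is identified with its restriction to $\Rp=\{x_2>0\}$, and $(\cdot,\cdot)$ is the scalar product of $L^2(\Rp)$. If $G$ is the inverse of the Dirichlet operator $-\Delta$ on $\Rp$, then $K*f=-\nabla^\perp Gf$ for odd $f$. Unless indicated otherwise, the constants $c,C$ and those in $\lesssim$, $\sim$ and $O(\cdot)$ depend only on the fixed dipole and on fixed cutoff functions.

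\section{Preliminaries}
\label{secprelim}

\subsection{Biot--Savart estimates and distant solutions}

Let $f\in C^\infty_c(\R^2)$ be odd, with $\|f\|_{L^\infty}\le M_0$. We use the classical bounds
\be
\label{bs}
\|K*f\|^2_{L^\infty}\lesssim\|f\|_{L^1}\|f\|_{L^\infty},\qquad\|K*f\|_{L^2}^2\lesssim\|x_2f\|_{L^1}\|f\|_{L^2},
\ee
\be
\label{logest}
\|\nabla K*f\|_{L^\infty}\lesssim\|K*f\|_{L^\infty}+M_0\Big(1+\log_+\frac{\|\nabla f\|_{L^\infty}}{M_0}\Big);
\ee
for the last two, see \cite[Lemmas 3.1 and 2.1]{CZ}.

\begin{lemma}[Assembly, \cite{CZ}]
\label{lemassembly}
Let $\omega_n$, $n\ge1$, be solutions of \eqref{euler} with odd data in $C_c^\infty(\R^2)$ such that, for every $m$,
\be
\label{summable}
\sum_n\Big(\|\omega_n(0)\|_{L^1}+\|K*\omega_n(0)\|_{L^2}+\|\omega_n(0)\|_{H^m}^2\Big)<\infty.
\ee
Let $\Sigma_n\subset[0,\infty)\times\R^2$ be compact sets. Then there are numbers $d_n$ such that $\omega_0=\sum_n\omega_n(0,\cdot-d_ne_1)$ belongs to $\cX$ and its solution satisfies
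$$|\nabla\omega(t,x+d_ne_1)-\nabla\omega_n(t,x)|\le1\quad\mbox{for }(t,x)\in\Sigma_n.$$
\end{lemma}

This is \cite[Lemma 2.4]{CZ} followed by the passage to the limit in \cite[Section 4.3, Step 4]{CZ}, which only uses \eqref{summable} and the disjointness of the translated supports.

Given compact time intervals $J_n$, we always take for $\Sigma_n$ the product of $J_n$ with a closed disk containing the $8$-neighborhoods of the supports of $\omega_n(t)$, $t\in J_n$. Then, for $t\in J_n$, $s\in(0,1]$ and $\ell>0$,
\be
\label{transfer}
[\omega(t)]_s\ge[\omega_n(t)]_s-9\pi,\qquad|\{|\nabla\omega(t)|\ge\ell\}|\ge|\{|\nabla\omega_n(t)|\ge\ell+1\}|.
\ee

\subsection{The smooth dipole}

Let $Q_L$ be the Lamb dipole with radius one and speed one. The function $(GQ_L-x_2)/x_2$ is radial and $C^1$; it is positive for $|x|<1$ and equals $|x|^{-2}-1$ for $|x|\ge1$, see \cite[Section 3.1]{CZ}. The next lemma collects \cite[Proposition 3.3]{CZ} and Steps 2 and 3 of the proof of \cite[Proposition 3.4]{CZ}.

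\begin{lemma}[Smooth stable dipole, \cite{CZ}]
\label{lemdipole}
For every $\eta>0$ there is $Q\in C^\infty_c(B_2)$, odd in $x_2$ and even in $x_1$, with the following properties.
\begin{enumerate}
\item {\em Traveling wave}: $Q=F(\Psi)$ on $\Rp$, where $\Psi=GQ-x_2$. The function $F$ is smooth, vanishes on $(-\infty,0]$, and is an increasing bijection of $[0,\infty)$.
\item {\em Closeness to the Lamb dipole}: $\|K*Q-K*Q_L\|_{W^{1,\infty}}\le\eta$.
\item {\em Coercivity}: let $\Phi(r)=\int_0^rF^{-1}$, $I(f)=(x_2,f)$, $E(f)=\frac12(Gf,f)$, and
$$\cH(f)=\int_{\Rp}\Phi(f)-E(f)+I(f),\qquad{\rm d}(f)=\inf_{z\in\R}\|f(\cdot+ze_1)-Q\|_{L^2}.$$
If $f\ge0$ on $\Rp$ is bounded with bounded support, $I(f)=I(Q)$, and ${\rm d}(f)$ is small enough, then ${\rm d}(f)^2\lesssim\cH(f)-\cH(Q)$.
\end{enumerate}
\end{lemma}

\section{The flow near the separatrix of the dipole}
\label{secdipole}

\subsection{The phase portrait}

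The velocity in the frame of the dipole is
$$V=K*Q-e_1=(\pa_2\Psi,-\pa_1\Psi),\qquad V^\perp=\nabla\Psi,$$
and we call $\phi_t$ its flow. Write $\Psi=x_2g$, so that $g(x)=\int_0^1V_1(x_1,rx_2)\,dr$. The function $g$ is smooth and even in each variable, and it is $O(\eta)$ close in $W^{1,\infty}$ to its analogue for the Lamb dipole.

We fix $\eta$ small once and for all. Then $\{g=0\}$ is a curve which is $C^1$ close to the unit circle, $\nabla g\ne0$ on this curve, $g>0$ exactly inside it, and $g\le-\frac12$ outside $B_2$. The curve meets the axis at two points $p_\pm$ near $\pm e_1$, around which $(x_2,g)$ are coordinates. We put
$$\Omega=\{g>0\}\cap\Rp,\qquad\lambda=\mp\pa_1g(p_\pm)>0.$$
Since
\be
\label{formulaV}
V=(g+x_2\pa_2g,\,-x_2\pa_1g),
\ee
there is $\psi_0>0$ such that
\be
\label{sizeV}
|V|\sim x_2+|g|,\qquad|\Psi|\lesssim|V|^2\lesssim1\qquad\mbox{on }\mathcal N=\{x\in\Rp:|\Psi|\le\psi_0\}.
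\ee
Indeed, near $p_\pm$ this is read from \eqref{formulaV}. Elsewhere in $\mathcal N$, one of $x_2$ and $|g|$ is small and the other is comparable to one.

For $|p|\le\psi_0$, let $Y_p(\tau)$ be the orbit of $V$ on $\{\Psi=p\}$ which crosses $\{x_1=0\}$ near $(0,1)$ at $\tau=0$. The orbit $Y_0$ is the arc $\{g=0\}\cap\Rp$, traversed from $p_+$ to $p_-$. By \eqref{formulaV}, its height $y(\tau)$ satisfies
\be
\label{height}
y(\tau)\sim|V(Y_0(\tau))|\sim e^{-\lambda|\tau|}.
\ee
For $p<0$, the orbit $Y_p$ is injective. Otherwise it would enclose a domain of $\Rp$, disjoint from the connected set $\{g\ge0\}$ because the latter meets the axis. In that domain $\Psi$ would be harmonic, hence equal to $p$, which contradicts \eqref{sizeV}.

\subsection{A moving frame}

\begin{lemma}[Linearized flow]
\label{lemframe}
Let $v(t,x)$ be a vector field, $C^1$ in $x$. Let $X(t)\in\mathcal N$ be a trajectory of $V+v$, and let $\xi'=(\nabla V+\nabla v)\xi$ along it. Write $\xi=aV+bV^\perp/|V|^2$, and put $\delta=|\nabla v|+|v|/|V|$. Then
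\be
\label{frame}
a'=Sb+O(\delta)\,a+O(\delta)\frac{b}{|V|^2},\qquad b'=\kappa a+O(\delta)\,b,
\ee
where
\be
\label{Skappa}
S=\frac{4\lambda^2\Psi}{|V|^4}+O\Big(\frac1{|V|}\Big),\qquad\kappa=V^\perp\cdot(\nabla v)V+O(|V||v|).
\ee
In particular $|S|\lesssim|V|^{-2}$, and
\be
\label{Dphi}
|D\phi_t(x)|\lesssim\frac{1+|t|}{|\Psi(x)|},\qquad x\in\mathcal N.
\ee
\end{lemma}

\begin{proof}
We have $a=V\cdot\xi/|V|^2$, $b=V^\perp\cdot\xi$, and $\frac d{dt}V(X)=(\nabla V)(V+v)$. As $\nabla V$ is trace free,
$$b'=((\nabla V)v)^\perp\cdot\xi+V^\perp\cdot(\nabla v)\xi,$$
which is the second equation. With $W=\nabla V+(\nabla V)^T$, we find in the same way
$$a'=\frac{V\cdot WV^\perp}{|V|^4}\,b+\frac{((\nabla V)v)\cdot(\xi-2aV)+V\cdot(\nabla v)\xi}{|V|^2}.$$
This is the first equation, with $S=V\cdot WV^\perp/|V|^4$.

At $x=p_\pm+\zeta$ with $\zeta$ small, Taylor's formula gives
$$\Psi=\mp\lambda\zeta_1\zeta_2+O(|\zeta|^3),\qquad V=\pm\lambda(-\zeta_1,\zeta_2)+O(|\zeta|^2),$$
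and $W=\pm2\lambda\,{\rm diag}(-1,1)+O(|\zeta|)$. Hence $V\cdot WV^\perp=4\lambda^2\Psi+O(|V|^3)$. Away from $p_\pm$ this identity is trivial, since $|V|\sim1$ there.

When $v=0$, $b$ is constant and $|a(t)-a(0)|\lesssim|t||b|/|\Psi|$. Together with \eqref{sizeV}, this gives \eqref{Dphi}.
\end{proof}

We next compare the arc with a nearby exterior streamline.

\begin{lemma}[Distance between streamlines]
\label{lemdistance}
There is $C_0\ge1$ such that, for $\beta>0$ small and $Y=Y_{-\beta}$, the following holds.
\begin{enumerate}
\item {\em Gap}: for $x\in\overline\Omega$ and $\tau\in\R$, $|x-Y(\tau)|\gtrsim g(x)+\min\{\sqrt\beta,\beta/x_2\}$.
\item {\em Alignment}: if $y=y(\tau)\ge C_0\sqrt\beta$ and $|\theta|\le1$, then
$$|Y(\tau+\theta)-Y_0(\tau)-\theta V(Y_0(\tau))|\lesssim\theta^2y+\beta/y.$$
\item {\em Separation}: if $y=y(\tau)\ge C_0\sqrt\beta$ and $\theta\in\R$, then
$$|Y(\tau+\theta)-Y_0(\tau)|\gtrsim y\min\{|\theta|,1\}+\beta/y.$$
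\end{enumerate}
\end{lemma}

\begin{proof}
\noindent{\bf Step 1:} Proof of (1). Let $d=|x-Y(\tau)|$. Since $g(Y(\tau))<0\le g(x)$, we have $g(x)+|g(Y(\tau))|\lesssim d$. Therefore $\beta=|\Psi(Y(\tau))|\lesssim(x_2+d)d$, and (1) follows.\\

\noindent{\bf Step 2:} Proof of (2). For $-\beta\le p\le0$, the vector $\xi=\pa_pY_p$ solves \eqref{frame} with $v=0$, $b=1$ and $a(0)=O(1)$. Suppose that $|Y_p(\tau')-Y_0(\tau')|\le y(\tau')/2$ for $|\tau'|\le|\tau|$. Then $|V(Y_p(\tau'))|\sim y(\tau')$, and \eqref{height} gives
$$|a(\tau')|\lesssim y(\tau')^{-2},\qquad|\pa_pY_p(\tau')|\lesssim y(\tau')^{-1}.$$
If $C_0$ is large, integration in $p$ improves the supposed bound. By continuity in $p$, we obtain
\be
\label{sametime}
|Y(\tau)-Y_0(\tau)|\lesssim\beta/y.
\ee
To conclude, apply $\phi_\theta$, which is uniformly Lipschitz for $|\theta|\le1$, and use $|Y_0''|\lesssim y$ on $[\tau-1,\tau+1]$.\\

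\noindent{\bf Step 3:} Proof of (3). Let $d=|Y(\tau+\theta)-Y_0(\tau)|$. By (1), $\beta/y\lesssim d$. If $|\theta|\le c_0$ with $c_0$ small, (2) then gives $|\theta|y\lesssim d$.

Let $|\theta|>c_0$, and suppose that $d\le c'y$ with $c'$ small. By \eqref{sametime}, both $Y(\tau)$ and $Y(\tau+\theta)$ lie within $O(c'y)$ of $Y_0(\tau)$. At such distances, $V$ is constant up to a relative error $O(c')$. Two points there with the same value of $\Psi$ are thus joined by a piece of orbit of duration $O(c')$. Since $Y$ is injective, $|\theta|\lesssim c'$, which is false for $c'$ small. Hence $d\gtrsim y$.
\end{proof}

\subsection{Reaction of the dipole to a weak perturbation}

The stability estimate of \cite{CZ} involves the square root of the size of the perturbation, and we need a linear bound. We use the splitting and the cancellation described in \cite[Section 2]{DMW} for Sadovskii dipoles, in a form where only the $L^1$ norm of the perturbation enters.

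\begin{lemma}[Linear response]
\label{lemresponse}
Let $R_0,D_0>0$, and let $T$ be large in terms of them. Let $w_0\in C^\infty_c(B_{R_0T})$ be odd, with $|w_0|\le1$ and $\|w_0\|_{L^1}\le M$, where $T^{-D_0}\le M\le T^{-7}$. Write the solution with datum $Q+w_0$ as $q+w$, where $q$ and $w$ are transported by its flow from $Q$ and $w_0$. Then there is $z\in C^1([0,T])$, with $z(0)=0$, such that $\eps(t)=q(t,\cdot+z(t)e_1)-Q$ satisfies
$$\|K*\eps(t)\|_{L^\infty}+|z'(t)-1|\le T^6M,\qquad0\le t\le T.$$
\end{lemma}

\begin{proof}
In this proof, constants may depend on $R_0$ and $D_0$.\\

\noindent{\bf Step 1:} Coercivity without the impulse constraint. Put $h=\cH(q)-\cH(Q)$ and $\iota=I(q)-I(Q)$. We claim that, if ${\rm d}(q)$ and $\iota$ are small,
\be
\label{coercive}
{\rm d}(q)^2\lesssim|h|+\iota^2.
\ee
Write $f_r=f(\cdot/r)$, and choose $r=1+O(\iota)$ so that $I(q_r)=I(Q)$. The dilation multiplies the three terms of $\cH$ by $r^2$, $r^4$ and $r^3$. Since $\int\Phi(q)=\int\Phi(Q)$, we have $E(q)-E(Q)=\iota-h$, and so
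$$\cH(q_r)=\cH(Q_r)+r^4h+(r^3-r^4)\iota.$$
The derivative of the polynomial $r\mapsto\cH(Q_r)$ at $r=1$ is $-(\Phi'(Q)-\Psi,\,x\cdot\nabla Q)=0$. Thus $\cH(q_r)-\cH(Q)\lesssim|h|+\iota^2$. Lemma \ref{lemdipole} (3) and the bound $\|Q_{1/r}-Q\|_{L^2}\lesssim|\iota|$ give \eqref{coercive}.\\

\noindent{\bf Step 2:} The $L^2$ bound. Fix $\varphi\in C_c^\infty(\Rp)$ with $(\pa_1Q,\varphi)\neq0$. While ${\rm d}(q)$ is small, the implicit function theorem provides a $C^1$ function $z$ with $z(0)=0$, $(\eps,\varphi)=0$ and $\|\eps\|_{L^2}\lesssim{\rm d}(q)$. We translate all functions by $z(t)e_1$.

The velocity is bounded, so all supports lie in a disk $B$ of radius $O(T)$. For $f$ supported in $B$ and $1<p\le2<\tilde p$, Young's inequality gives
\be
\label{young}
\|K*f\|_{L^2(B)}\lesssim_pT\|f\|_{L^p},\qquad\|K*f\|_{L^\infty}\lesssim_{\tilde p}T\|f\|_{L^{\tilde p}}.
\ee
For $p$ close to one, $\|w\|_{L^p}\le M^{1/p}\le TM$. Hence $v_w=K*w$ satisfies $\|v_w\|_{L^2(B)}\lesssim T^2M$.

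The field $K*q$ changes neither $I(q)$ nor $E(q)$. Therefore
$$\iota'=(q,v_{w,2}),\qquad h'=-\big(Q+\eps,\ v_w\cdot\nabla(\Psi+G\eps)\big).$$
The term $(Q,v_w\cdot\nabla\Psi)$ vanishes, since $F(\Psi)\nabla\Psi$ is the gradient of a function which is zero outside $\Omega$. It follows that
$$|\iota'|\lesssim T^2M,\qquad|h'|\lesssim T^3M\|\eps\|_{L^2}.$$
By \eqref{coercive}, the supremum $e_*$ of $\|\eps\|_{L^2}$ satisfies $e_*^2\lesssim T^4Me_*+T^6M^2$. Thus $\|\eps\|_{L^2}\lesssim T^4M$, and by continuity this holds on all of $[0,T]$.\\

\noindent{\bf Step 3:} Conclusion. Since $\|\eps\|_{L^\infty}\lesssim1$, the second bound in \eqref{young} with $\tilde p$ close to $2$ gives $\|K*\eps\|_{L^\infty}\lesssim T^{11/2}M$. Differentiating $(\eps,\varphi)=0$, we get
$$(z'-1)(Q+\eps,\pa_1\varphi)=(\eps,V\cdot\nabla\varphi)+\big(Q+\eps,\,(K*\eps+v_w)\cdot\nabla\varphi\big),$$
whence $|z'-1|\lesssim T^5M$.
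\end{proof}

\section{Chaotic stretching on a finite time interval}
\label{secfinite}

The purpose of this section is the following result.

\begin{proposition}[Exponential growth up to time $T$]
\label{propmain}
For every integer $k\ge1$ there are $c_k>0$ and $C_k\ge1$ such that, for every integer $T\ge C_k$, some solution $\omega^{k,T}$ of \eqref{euler} has the following properties.
\begin{enumerate}
\item {\em Data}: $\omega^{k,T}(0)=Q+w_0$, where $w_0\in C_c^\infty(\R^2)$ is odd and nonnegative on $\Rp$, and
$$\|w_0\|_{L^1}+\|w_0\|_{H^k}+\|K*w_0\|_{L^2}\le\frac1T,\qquad\|D^mw_0\|_{L^2}\lesssim_mT^{mC_k}\quad(m\ge0).$$
\item {\em Growth}: for $C_k\log T\le t\le T$,
$$[\omega^{k,T}(t)]_{1/k}\ge e^{c_kt},\qquad\big|\big\{|\nabla\omega^{k,T}(t)|\ge e^{c_kt}\big\}\big|\ge T^{-C_k}.$$
\end{enumerate}
\end{proposition}

\subsection{The initial data}

\noindent{\it Parameters}. We set
\be
\label{parameters}
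A=T^{8k},\quad N=T^{13}A,\quad\beta=\frac1{T^3N},\quad\mu=\beta^D,\quad\alpha=T^{13}\mu N=\frac{\mu N^2}A.
\ee
The exponent $D$ is large in terms of $k$ and $Q$, and then $T$ is large in terms of $k$, $Q$ and $D$. The numbers $T$, $A$ and $N$ are less than $1/\beta$. Hence any of their powers which does not depend on $D$ is absorbed by a small power of $\mu$. For example, $\mu\le\alpha\le\mu^{9/10}$.

\medskip

\noindent{\it The chain and the marker}. Let $Y=Y_{-\beta}$ and $Z_j(t)=Y(t-j/N)$. Fix $0\le\chi_1\in C_c^\infty(B_1)$ with integral one, and $0\le\chi_2\in C_c^\infty((\frac12,5))$ with $\chi_2(r)=r$ on $[1,4]$. Let $w_0=w_0^{\rm c}+w_0^{\rm m}$ be the odd function given on $\Rp$ by
\be
\label{data}
w^{\rm c}_0(x)=\sum_{j=0}^{NT}\frac\mu{\beta^{12}}\,\chi_1\Big(\frac{x-Z_j(0)}{\beta^6}\Big),\qquad w_0^{\rm m}=\mu^{k+2}\chi_2\Big(\frac\Psi\alpha\Big).
\ee
We call the terms of $w^{\rm c}_0$ the {\it vortices}. Their centers lie in a disk of radius $O(T)$, at heights between $c\beta$ and $C$. The support of $w_0$ has bounded area, and
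\be
\label{datasize}
\|w_0\|_{L^1}\lesssim\mu NT=T^{-12}\alpha,\qquad\|w_0\|_{C^k}\le\mu^{9/10},\qquad\|D^mw_0\|_{L^\infty}\lesssim_m\mu^{-m}.
\ee
With \eqref{bs}, this proves item (1) of Proposition \ref{propmain}.

\medskip

\noindent{\it The moving frame}. We apply Lemma \ref{lemresponse} and translate everything by $z(t)e_1$, which does not affect item (2). From now on, $\omega=Q+\eps+w^{\rm c}+w^{\rm m}$ denotes the translated vorticity. It is transported by $V+v$, where
$$v=v^{\rm c}+v^{\rm r},\qquad v^{\rm c}=K*w^{\rm c},\qquad v^{\rm r}=K*(\eps+w^{\rm m})+(1-z')e_1.$$
With $y_1=2C_0\sqrt\beta$, we shall follow the particles of the layer
$$\cL=\{x\in\Rp:\alpha<\Psi<4\alpha\},\qquad\Lt=\cL\cap\{x_2\ge y_1\},\qquad\Lb=\cL\setminus\Lt.$$

\subsection{Size of the perturbation}

\begin{lemma}[The perturbed velocity]
\label{lemsize}
The following bounds hold on $[0,T]$.
\begin{enumerate}
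\item {\em Position of the chain}: the $j$-th vortex is supported in $B_{\beta^4}(Z_j(t))$.
\item {\em Global bounds}: $\|v\|_{W^{1,\infty}}\le\mu^{4/5}$ and $\|v^{\rm r}\|_{W^{1,\infty}}\lesssim T^{-4}\alpha$.
\item {\em Bounds in the layer}: $|V||v|\lesssim T^{-4}\alpha$ on $\cL$, and $|V|^2|\nabla v|\lesssim T^{-4}\alpha$ on $\Lb$.
\end{enumerate}
\end{lemma}

\begin{proof}
\noindent{\bf Step 1:} Proof of (1). By Lemma \ref{lemresponse}, \eqref{bs} and \eqref{datasize},
$$\|v^{\rm r}\|_{L^\infty}\lesssim T^{-6}\alpha,\qquad\|v\|_{L^\infty}\lesssim\mu^{9/10}.$$
Let $X$ be a trajectory with $|X(0)-Z_j(0)|\le\beta^6$. Then $|\Psi(X)+\beta|\le\beta/2$ on $[0,T]$. The identity
$$X(t)-\phi_t(X(0))=\int_0^tD\phi_{t-t'}(X(t'))\,v(t',X(t'))\,dt'$$
and \eqref{Dphi} give $|X(t)-Z_j(t)|\lesssim T\beta^{-1}(\beta^6+T\mu^{9/10})$, which proves (1).\\

\noindent{\bf Step 2:} Proof of (2). For $x\in\overline\Omega$, put $d_j=|x-Z_j(t)|$. By Lemma \ref{lemdistance} (1), $d_j\gtrsim g(x)+\beta$. The mirror images of the vortices are farther away, so that
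\be
\label{chainfield}
|v^{\rm c}|\lesssim\mu\sum_j\frac1{d_j},\qquad|\nabla v^{\rm c}|\lesssim\mu\sum_j\frac1{d_j^2}\qquad\mbox{on }\overline\Omega.
\ee
As $F'(0)=0$, we have $|\nabla Q|\lesssim g_+$. Thus $|v^{\rm c}\cdot\nabla Q|\lesssim\mu NT$. From
$$\pa_t\eps+(V+v)\cdot\nabla\eps=-v\cdot\nabla Q,\qquad\eps(0)=0,$$
we deduce that $\|\eps\|_{L^\infty}\lesssim T^{-5}\alpha$.

As long as $\|\nabla v\|_{L^\infty}\le1$, the gradients of $Q+\eps$, $w^{\rm c}$ and $w^{\rm m}$ are at most $e^{CT}$. Then \eqref{logest} gives
$$\|\nabla v^{\rm r}\|_{L^\infty}\lesssim T^{-4}\alpha,\qquad\|\nabla v^{\rm c}\|_{L^\infty}\lesssim T\mu^{9/10}.$$
These bounds hold at $t=0$, and by continuity they hold on $[0,T]$.\\

\noindent{\bf Step 3:} Proof of (3). Only $v^{\rm c}$ remains to be estimated. On $\Lb$, Lemma \ref{lemdistance} (1) gives $d_j\gtrsim g+\sqrt\beta\gtrsim|V|$. Hence $|V||v^{\rm c}|+|V|^2|\nabla v^{\rm c}|\lesssim\mu NT$ there.

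On $\Lt$ we have $0<g\le4\alpha/y_1$. So $x$ is within $\beta^4$ of a point $Y_0(\tau)$ with $y(\tau)\ge C_0\sqrt\beta$. With $\theta_j=t-\tau-j/N$, Lemma \ref{lemdistance} (3) yields
$$|V||v^{\rm c}|\lesssim\sum_j\frac\mu{\min\{|\theta_j|,1\}+\beta}\lesssim\mu\Big(\frac1\beta+N\log N+NT\Big)\lesssim T^{-10}\alpha.\qedhere$$
\end{proof}

\noindent{\it Motion in the layer}. By (3), $|\frac d{dt}\Psi(X)|\lesssim T^{-4}\alpha$ in $\cL$. Consequently:
\be
\label{confined}
\mbox{if $\tfrac32\alpha\le\Psi(X)\le\tfrac72\alpha$ at one time in $[0,T]$, then $X\in\cL$ on $[0,T]$.}
\ee
Since $v_2$ vanishes on the axis, \eqref{formulaV} gives $\frac d{dt}\log X_2=-\pa_1g+O(\mu^{4/5})$. In small fixed neighborhoods of $p_\pm$, this derivative belongs to $\pm[\lambda/2,2\lambda]$. Outside these neighborhoods, $\cL$ consists of two strips of width $O(\alpha)$, one along the arc and one along the axis, and each is crossed in a time comparable to one.

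A particle which stays in $\cL$ therefore passes alternately through $\Lt$ and $\Lb$, as follows.
\begin{itemize}
\item A passage through $\Lt$ lasts $O(\log\frac1\beta)$. It crosses $\{x_1=0\}$ once, transversally and with speed comparable to one, at a time $t_*$ which we call its {\it crossing time}.
\item A passage through $\Lb$ lasts $O(\log\frac1\alpha)$. If it is complete, it spends a time $\gtrsim1$ in the region where $X_2\sim g\sim\sqrt\alpha$.
\end{itemize}

\subsection{Twists and kicks}

We write \eqref{frame} in the variables $(a,\tilde b)$, where $\tilde b=b/\alpha$. On $\cL$ we have $|V|^2\gtrsim\alpha$, and so $\delta\le\mu^{1/4}$. Hence
\be
\label{system}
\frac d{dt}\begin{pmatrix}a\\\tilde b\end{pmatrix}=\left[\begin{pmatrix}0&\alpha S\\\kappa/\alpha&0\end{pmatrix}+O(\mu^{1/4})\right]\begin{pmatrix}a\\\tilde b\end{pmatrix},\qquad|\xi|\lesssim|a|+|\tilde b|\lesssim\frac{|\xi|}\alpha.
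\ee

\begin{lemma}[Transition matrices]
\label{lemmatrices}
Consider a trajectory in $\cL$, at times in $[0,T]$.
\begin{enumerate}
\item {\em Twist}: over a time interval spent in $\Lb$, the transition matrix of \eqref{system} is
$$\begin{pmatrix}1&\sigma\\0&1\end{pmatrix}+O(T^{-3}),\qquad|\sigma|\lesssim_k\log T.$$
For a complete passage, $\sigma\gtrsim1$.
\item {\em Kick}: over a complete passage through $\Lt$ with $\dist(Nt_*,\Z)\ge T^{-2}$, the transition matrix is
$$\begin{pmatrix}1&0\\\nu&1\end{pmatrix}+O(T^{-3}),\qquad A\le|\nu|\le T^5A.$$
Over any part of this passage, its norm is $O(T^5A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\noindent{\bf Step 1:} The twist. On $\Lb$ we have $|\alpha S|\lesssim1$, and $|\kappa|/\alpha\lesssim T^{-4}$ by Lemma \ref{lemsize}. The duration is $O_k(\log T)$, so Duhamel's formula gives the stated form with $\sigma=\alpha\int S\,dt$. In \eqref{Skappa}, the main term of $\alpha S$ is positive, and it is comparable to one where $|V|\sim\sqrt\alpha$. The remainder is $O(\sqrt\alpha)$. Hence $\sigma\gtrsim1$ for a complete passage.\\

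\noindent{\bf Step 2:} Reduction of the kick to point vortices. Put $\tau=t-t_*$. We have $|X(t_*)-Y_0(0)|\lesssim\alpha$, and the passage lasts $O(\log\frac1\beta)$. By Gronwall's lemma,
$$|X(t)-Y_0(\tau)|\le\beta^{-C}\mu^{4/5}\le\beta^4$$
during the passage, with $C$ independent of $D$. In particular $y=y(\tau)\ge C_0\sqrt\beta$ throughout, and $y\sim\sqrt\beta$ at both ends.

We have $Z_j(t)=Y(\tau+\theta_j)$, where $\theta_j=t_*-j/N$ does not depend on time. Since $t_*\in[0,T]$, the assumption on $t_*$ gives
\be
\label{phases}
T\beta\le\min_j|\theta_j|\le\frac1N,\qquad N^2\le\sum_j\theta_j^{-2}\lesssim T^4N^2.
\ee

We compute $\kappa$ from \eqref{Skappa}, up to errors $O(T^{-4}\alpha)$. By Lemma \ref{lemsize}, we may drop $v^{\rm r}$ and the term $O(|V||v|)$. We may also replace $X(t)$ by $Y_0(\tau)$, and the $j$-th vortex by a point mass at $Z_j(t)$. Indeed, all distances are $\gtrsim\beta$, so this costs $O(\mu NT\beta^4\beta^{-3})$. Finally, fix a small constant $c_*$. The mirror images, and the vortices with $|\theta_j|>c_*$, are at distance $\gtrsim y\sim|V|$ and contribute $O(\mu NT)$.

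For $v=\nabla^\perp f$, one has $V^\perp\cdot(\nabla v)V=D^2f(V,V)$. Applying this to the logarithm, we arrive at
\be
\label{kappasum}
\kappa=-\frac\mu{2\pi}\sum_{|\theta_j|\le c_*}\kappa_j+O(T^{-4}\alpha),\qquad\kappa_j=\frac{|V|^2\cos2\vartheta_j}{|\zeta_j|^2}.
\ee
Here $V=V(Y_0(\tau))$, $\zeta_j=Y(\tau+\theta_j)-Y_0(\tau)$, and $\vartheta_j$ is the angle between these two vectors.\\

\noindent{\bf Step 3:} All nearby vortices act with the same sign. By Lemma \ref{lemdistance} (2), we can choose $c_*$ small and $C_*$ large so that
$$|\zeta_j-\theta_jV|\le\frac{|\theta_j||V|}{10}\qquad\mbox{when}\quad|\theta_j|\le c_*\ \mbox{ and }\ y^2\ge\frac{C_*\beta}{|\theta_j|}.$$
At these times $\kappa_j$ is positive and comparable to $\theta_j^{-2}$. By \eqref{phases}, they include all times with $y^2\ge C_*/T$, so their total duration is $\gtrsim\log T$.

At the other times, Lemma \ref{lemdistance} (3) gives $|\kappa_j|\lesssim y^4/\beta^2$. By \eqref{height}, the integral of this bound over $\{y^2\le C_*\beta/|\theta_j|\}$ is $O(\theta_j^{-2})$. For $T$ large, we conclude that
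$$\theta_j^{-2}\log T\lesssim\int\kappa_j\,dt\le\int|\kappa_j|\,dt\lesssim_k\theta_j^{-2}\log T.$$
Let $\nu=\alpha^{-1}\int\kappa\,dt$. From \eqref{phases}, \eqref{kappasum} and $\mu N^2/\alpha=A$, we get
$$A\le|\nu|\le\frac1\alpha\int|\kappa|\,dt\le T^5A\le\frac1\beta.$$
On $\Lt$ we also have $|\alpha S|\lesssim\alpha/\beta\le\mu^{1/4}$. Duhamel's formula now gives (2), with an error $O(\mu^{1/4}\beta^{-3})$.
\end{proof}

We call a trajectory {\it admissible} on $[0,t]$ if it stays in $\cL$, begins and ends in $\Lb$, and satisfies $\dist(Nt_*,\Z)\ge T^{-2}$ at each crossing time $t_*\in[0,t]$. The number $n$ of these crossing times obeys
\be
\label{count}
n\lesssim T,\qquad n+1\gtrsim_k\frac t{\log T}.
\ee

\begin{lemma}[Stretching along admissible trajectories]
\label{lemstretch}
Let $X$ be admissible on $[0,t]$, where $t\le T$, with $n\ge1$ crossings.
\begin{enumerate}
\item {\em Upper bound}: for $0\le t'\le t$, the differential at $X(t)$ of the flow map from time $t$ to time $t'$ has norm at most $\alpha^{-2}(T^6A)^n$.
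\item {\em Lower bound}: $|(V\cdot\nabla\omega)(t,X(t))|\ge\mu^{k+2}(A/T)^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Between $t'$ and $t$ there are at most $n$ kicks and $n+1$ twists. The product of their norms is at most $T(T^6A)^n$, and by \eqref{system} the return to Euclidean coordinates costs $O(1/\alpha)$. A $2\times2$ matrix of determinant one has the same norm as its inverse. This proves (1).

For (2), start \eqref{system} from $(a,\tilde b)=(1,0)$. At the first entrance into $\Lt$, we have $a\sim1$ and $|\tilde b|\lesssim|a|$. Whenever a vector enters $\Lt$ with $a=a_{\rm in}$ and $|\tilde b|\lesssim|a_{\rm in}|$, it leaves with
$$|\tilde b|\ge\frac A2|a_{\rm in}|,\qquad|a|\le2|a_{\rm in}|\le\frac4A|\tilde b|.$$
During the next twist, $\tilde b$ changes by a factor $1+O(T^{-3})$. If this twist is complete, then $|a|\gtrsim|\tilde b|$ at its end, because $\sigma\gtrsim1$. By induction, $|\tilde b(t)|\ge(cA)^n\ge(A/T)^n$.

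The vector $\xi=-\nabla^\perp\omega$ solves the linearized equation along $X$, and its second component in the frame is $b=-V\cdot\nabla\omega$. On $\cL$ we have $\omega(0)=F(\Psi)+\mu^{k+2}\Psi/\alpha$. Thus $\xi(0)=a_0V$ with $a_0\ge\mu^{k+2}/\alpha$, and (2) follows.
\end{proof}

\subsection{Proof of Proposition \ref{propmain}}

Item (2) remains to be proved. Fix $t\in[C_k\log T,T]$, with $C_k$ so large that \eqref{count} forces $n\ge1$.\\

\noindent{\bf Step 1:} Many particles are admissible. Let $\cL'=\{x\in\Rp:2\alpha\le\Psi\le3\alpha\}$. Using the coordinates $(x_2,g)$ near $p_\pm$, we find
$$|\cL'|\gtrsim\alpha\log\frac1\alpha,\qquad\big|\cL\cap\{x_2\ge y_1/2\}\big|\lesssim\alpha\log\frac1\beta.$$
Since $D$ is large, the second area is at most $|\cL'|/4$.

By \eqref{confined}, the particles which start in $\cL'$ stay in $\cL$. We discard those whose height is at least $y_1/2$ at time $0$ or at time $t$. As the flow preserves area, at least half of $\cL'$ remains.

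We also discard the particles which have a crossing time in
$$\mathcal T=\{t'\in[0,T]:\dist(Nt',\Z)<2T^{-2}\},\qquad|\mathcal T|\le4/T.$$
Their area is bounded by the flux, during the times $\mathcal T$, through the segment $\Lt\cap\{x_1=0\}$. This segment has length $O(\alpha)$, so the flux is $O(\alpha/T)$.

The remaining particles have area at least $\alpha$. We sort them according to their number of crossings. By \eqref{count}, there is one value $n$ for which their positions at time $t$ form a set $\mathcal G$ with $|\mathcal G|\ge\alpha/T^2\ge\mu$. By Lemma \ref{lemstretch} (2),
\be
\label{gradG}
|\nabla\omega(t)|\gtrsim\mu^{k+2}T^n\quad\mbox{on }\mathcal G.
\ee

\noindent{\bf Step 2:} Their neighbors are admissible. Let $x\in\mathcal G$ and
$$h=\alpha^5(T^6A)^{-n}.$$
For $0\le r\le h$, let $X^r$ be the trajectory with $X^r(t)=\phi_r(x)$. It stays in $\cL$ by \eqref{confined}, since $\Psi(\phi_r(x))=\Psi(x)$.

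Suppose that $|X^r-X^0|\le\alpha^2$ on $[0,t]$. Then $X^r$ begins and ends in $\Lb$. By transversality, its crossing times are those of $X^0$ up to shifts $O(\alpha^2)$, which are much smaller than $T^{-2}/N$. Hence $X^r$ is admissible, with the same $n$. By Lemma \ref{lemstretch} (1), $|\pa_rX^r|\lesssim\alpha^{-2}(T^6A)^n$ on $[0,t]$.

As long as the supposition holds, integration in $r$ improves it to $|X^r-X^0|\lesssim\alpha^3$. By continuity, it holds for all $r\in[0,h]$. Lemma \ref{lemstretch} (2) then applies at every point $\phi_r(x)$. In particular $V\cdot\nabla\omega(t)$ does not change sign on this arc, and
\be
\label{oscillation}
|\omega(t,\phi_h(x))-\omega(t,x)|\ge h\,\mu^{k+2}(A/T)^n,\qquad x\in\mathcal G.
\ee

\noindent{\bf Step 3:} The fractional norm. Let $s=1/k$ and $f=\omega(t)$, and let $f^h$ be a mollification of $f$ at scale $h$. By \eqref{seminorm},
$$\|f-f^h\|_{L^1(B_2)}+h\|\nabla f^h\|_{L^1(B_2)}\lesssim h^s[f]_s.$$
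The maps $\phi_r$ preserve the area and the set $\Omega\subset B_2$. Therefore
$$\int_\Omega|f\circ\phi_h-f|\le2\|f-f^h\|_{L^1(\Omega)}+h\|V\cdot\nabla f^h\|_{L^1(\Omega)}\lesssim h^s[f]_s.$$
We insert \eqref{oscillation}, and use $|\mathcal G|\ge\mu$, $\alpha\ge\mu$ and $A^s=T^8$:
\be
\label{fractional}
[\omega(t)]_s\gtrsim\mu^{k+3}h^{1-s}\Big(\frac AT\Big)^n\ge\mu^{k+8}\Big(\frac{A^s}{T^7}\Big)^n=\mu^{k+8}T^n.
\ee
By \eqref{count}, $T^{n+1}\ge e^{2c_kt}$ for some $c_k>0$. Moreover, $\mu$ is a negative power of $T$ which depends only on $k$. If $C_k$ is large enough, \eqref{gradG} and \eqref{fractional} give item (2).\hfill$\Box$

\section{Finite energy solutions: proofs of Theorems \ref{thmmain} and \ref{thmarea}}
\label{secproofs}

For $a,r>0$, the function
\be
\label{rescaled}
\tilde\omega(t,x)=a\,\omega^{k,T}(at,x/r)
\ee
solves \eqref{euler}. This scaling multiplies the $L^1$ norm of the vorticity and the $L^2$ norm of the velocity by $ar^2$, and the norm $\|D^m\omega\|_{L^2}$ by $ar^{1-m}$. For $r\le1$, we also have $[\tilde\omega(t)]_s\ge ar^2[\omega^{k,T}(at)]_s$. Note that $\|\omega^{k,T}(0)\|_{H^m}\le\|Q\|_{H^m}+1$ whenever $k\ge m$.

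\subsection{Proof of Theorem \ref{thmmain}}

We use two families of components, with the towers of times introduced in \cite[Section 4.3]{CZ}. The remark that the amplitudes can be enlarged is due to \cite{DMW}. The new point here is to let $k$ tend to infinity along each family.\\

\noindent{\bf Step 1:} The components for the sequence of times. For $j\ge1$, let $\omega_j'$ be \eqref{rescaled} with $k=j$, $a=2^{-j}$, $r=1$ and $T=\tau_j$, and put $t_j=2^j\tau_j$. Since $\Gamma(t)=o(t)$ and $\gamma(t)\to\infty$, we can choose the integer $\tau_j$ so large that Proposition \ref{propmain} applies at time $\tau_j$, and that
$$2^{-j}e^{c_j\tau_j}\ge e^{j\Gamma(t_j)}+9\pi,\qquad\gamma(t_j)\ge C_j.$$
Then
\be
\label{first}
[\omega_j'(t_j)]_{1/j}\ge e^{j\Gamma(t_j)}+9\pi,\qquad\big|\big\{|\nabla\omega_j'(t_j)|\ge e^{j\Gamma(t_j)}+1\big\}\big|\ge t_j^{-\gamma(t_j)}.
\ee
This family satisfies \eqref{summable}, because $k\ge m$ for all but finitely many of its members.\\

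\noindent{\bf Step 2:} The components for all large times. Let $T_0=100$ and $T_j=\lceil\exp\sqrt{T_{j-1}}\,\rceil$. We have $T_j\le e^{T_{j-1}}$, while $E_j=\sqrt{T_j}/3$ satisfies $E_j\ge e^{E_{j-1}}$. Therefore
\be
\label{logstar}
\log_*t=j+O(1)\quad\mbox{for }t\in[T_{j-1},T_j].
\ee
For $j$ large, define
$$b_j=(\log j)^2\max_{n\le2j}\Lambda(n),\qquad a_j=\frac{b_j}j,\qquad r_j=\frac1{b_j}.$$
Since $(\log j)^2\le b_j=j^{o(1)}$, the series $\sum a_jr_j^2$ and $\sum(a_jr_j^{1-m})^2$ converge for every $m$. Choose $k_j\to\infty$ so slowly that $C_{k_j}\le j$ and $c_{k_j}\ge1/\log j$ for $j$ large. Let $\omega_j''$ be \eqref{rescaled} with parameters $(k_j,T_j,a_j,r_j)$. This family also satisfies \eqref{summable}.

For $j$ large and $t\in[T_{j-1},T_j]$, we have $j\log T_j\le T_{j-1}/j\le a_jt\le T_j$. Hence Proposition \ref{propmain} gives
\be
\label{second}
[\omega_j''(t)]_{1/k_j}\ge\frac1{j^2}\exp\Big(\frac{b_jt}{j\log j}\Big).
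\ee

\noindent{\bf Step 3:} Conclusion. Apply Lemma \ref{lemassembly} to the union of the two families, with the time intervals $\{t_j\}$ and $[T_{j-1},T_j]$. The resulting datum is odd and nonnegative on $\Rp$.

Fix $s>0$. For $j$ large, $1/j\le s$ and $1/k_j\le s$. By \eqref{transfer}, the bounds \eqref{first} imply \eqref{mainseq} and \eqref{mainset}. Likewise, \eqref{second} and \eqref{logstar} give, for $t\in[T_{j-1},T_j]$ and $j$ large,
$$\log[\omega(t)]_s\ge\frac{b_jt}{2j\log j}\ge\frac{\log j}4\cdot\frac{t\,\Lambda(\log_*t)}{\log_*t}.$$
This is \eqref{mainall}. The last assertion of the theorem follows from \eqref{dominated}.\hfill$\Box$

\subsection{Proof of Theorem \ref{thmarea}}

\noindent{\bf Step 1:} The lower bound. We now keep $k=1$ and dilate. For $j$ large, let $T=2^j$ and $R=T^{C_1}$, and let $\omega_j$ be \eqref{rescaled} with $r=R$ and $a=R^{-3}$. By Proposition \ref{propmain} (1),
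$$\|\omega_j(0)\|_{L^1}+\|K*\omega_j(0)\|_{L^2}\lesssim R^{-1},\qquad\|D^m\omega_j(0)\|_{L^2}\lesssim_mR^{-2},$$
so \eqref{summable} holds.

The intervals $J_j=[R^3\sqrt T,R^3T]$ cover all large times. For $t\in J_j$, Proposition \ref{propmain} (2) shows that
$$|\nabla\omega_j(t)|\ge R^{-4}e^{c_1\sqrt T}\ge\exp(T^{1/3})+1$$
on a set of area at least $R^2T^{-C_1}=R$. With $\gamma_0=1/(9C_1+3)$, we have $t^{\gamma_0}\le T^{1/3}\le R$ on $J_j$. Lemma \ref{lemassembly} and \eqref{transfer} give item (1).\\

\noindent{\bf Step 2:} The upper bound. Let $X(t,\cdot)$ be the flow of $u$, and put
$$\mathcal I(x)=\int_0^t|\nabla u(t',X(t',x))|\,dt'.$$
Then $|\nabla\omega(t,X(t,x))|\le e^{\mathcal I(x)}\|\nabla\omega_0\|_{L^\infty}$. By area preservation and the Calder\'on--Zygmund inequality, for $p\ge2$,
$$\|\mathcal I\|_{L^p}\lesssim pt\|\omega_0\|_{L^p}\le pt\big(\|\omega_0\|_{L^1}+\|\omega_0\|_{L^\infty}\big).$$
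Chebyshev's inequality yields \eqref{upper}.\hfill$\Box$

\end{document}
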